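\documentclass[10pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\usepackage{enumerate}
\usepackage{fullpage}

\newtheorem*{mainthm*}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\PB}{PB}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}

\title{Least dilatation of pure surface braids, up to a bounded error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the least dilatation of a pseudo-Anosov pure braid with $n$ strands on a closed surface of genus $g$, up to an additive error independent of $g$ and $n$. It lies within a bounded distance of the solution of $t^n=(1+2/\sqrt t)^{4g-2}$. In particular, it is asymptotic to $16(g/n)^2/\log^2(g/n)$ as $g/n$ tends to infinity.
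\end{abstract}

\section{Introduction}

Fix a closed oriented surface $S_g$ of genus $g\geq 2$ with $n\geq 1$ marked points. The {\bf pure surface braid group} $\PB_n(S_g)$ consists of the mapping classes that fix every marked point and become trivial when the marked points are forgotten. We write $\lambda(f)$ for the {\bf dilatation} of a pseudo-Anosov class $f$, and $L(\PB_n(S_g))$ for the smallest value of $\log\lambda(f)$ in this group. Let $\Lambda_{g,n}$ be the unique solution $t>1$ of
\[t^{\,n}=\left(1+\frac{2}{\sqrt t}\right)^{4g-2}.\]

\begin{mainthm*}
There is a universal constant $C$ such that, for all $g\geq2$ and $n\geq1$,
\[\Lambda_{g,n}-C\ \leq\ e^{L(\PB_n(S_g))}\ \leq\ \Lambda_{g,n}+C.\]
If $g\geq Cn$, then $e^{L(\PB_n(S_g))}\geq\Lambda_{g,n}$.
\end{mainthm*}

As $g/n\to\infty$ we have $\sqrt{\Lambda_{g,n}}\,\log\Lambda_{g,n}\sim 8g/n$. The Main Theorem therefore gives
\[L(\PB_n(S_g))=2\log\frac gn-2\log\log\frac gn+\log 16+o(1).\]

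For comparison, Penner \cite{Pen} showed that the least entropy in the mapping class group of $S_g$ has order $1/g$, and Farb--Leininger--Margalit \cite{FLM} showed that in the Torelli group it has order $1$. For pure surface braids, the best earlier bounds we know of are those of Loving \cite{Lov}.

\begin{thm}[Loving]\label{thm:loving}
There are constants $c,c'>0$ such that, for $g\geq2$ and $n\geq1$,
\[c\log\left\lceil\frac{\log g}{n}\right\rceil+c\leq L(\PB_n(S_g))\leq c'\log\left\lceil\frac gn\right\rceil+c'.\]
\end{thm}

For $n\leq 2g$ her explicit upper bound is $4\log\lceil 2g/n\rceil+4\log7$. More was known for the point pushing subgroup $\PB_1(S_g)$, by work of Dowdall \cite{Dow} and Aougab--Taylor \cite{AT}.

\begin{thm}[Dowdall, Aougab--Taylor]
For $g\geq2$, $\ \frac15\log(2g)\leq L(\PB_1(S_g))\leq4\log g+O(1)$.
\end{thm}

Thus the Main Theorem is new even for one strand. We make no attempt to optimize $C$. When $g/n$ is bounded, the Main Theorem adds nothing to Theorem \ref{thm:loving}, whose upper bound we use in that range. On the way we prove the following explicit inequality, which has no restriction on $g/n$.

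\begin{thm}\label{thm:explicit}
If $f\in\PB_n(S_g)$ is pseudo-Anosov with dilatation $\lambda$, then $\lambda^n\geq(1+1/\sqrt\lambda)^{4g-2}$.
\end{thm}

Here is a heuristic for $\Lambda_{g,n}$. A marked point that drags a lamination of weight $w$ leaves behind a trail of weight $2w$, which the next point to cross its path picks up. Where two strands cross, their weights are thus multiplied by $1+2\rho$ and $1+2/(\lambda\rho)$ for some $\rho>0$. The product of these factors is at least $(1+2/\sqrt\lambda)^2$. A filling system of strands has at least $2g-1$ crossings, and in one period the product of all the weights grows by $\lambda^n$.

For one strand, this picture of dragging underlies Dowdall's work \cite{Dow}. It is not a proof, since trails can cancel and the strands of a pseudo-Anosov braid may all be null-homotopic. We instead find the crossings among the invariant prongs of fixed points, and we order them using Le Calvez's foliation by Brouwer lines \cite{LeC}. The use of this foliation to obtain entropy from crossing trajectories is due to Le Calvez--Tal \cite{LT}; see also Chor--Meiwes \cite{CM}.

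\subsection*{Outline of the Paper}
Section \ref{sec:prelim} collects what we need about flat structures and Brouwer lines. Section \ref{sec:upper}, which is independent of the rest, proves the upper bound. Section \ref{sec:events} defines the crossings and weights of an arbitrary pseudo-Anosov pure braid. We prove Theorem \ref{thm:explicit} in Section \ref{sec:explicit} and refine the argument in Section \ref{sec:sharp} to finish the Main Theorem. The appendix proves a proposition about Brouwer lines stated in Section \ref{sec:prelim}.

\section{Preliminaries}\label{sec:prelim}

Except in Section \ref{sec:upper}, $f$ is the pseudo-Anosov representative of an element of $\PB_n(S_g)$, and $\lambda=\lambda(f)$. See \cite{FLP,FM} for background.

\subsection{The Flat Structure}

We call the leaves stretched by $f$ {\bf horizontal} and those contracted by $f$ {\bf vertical}. The {\bf height} of a path is its measure transverse to the horizontal foliation, so $f$ divides heights by $\lambda$. No leaf segment joins two singular or periodic points, and every infinite half-leaf is dense.

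A {\bf pole} is a one-pronged singularity. Poles occur only at marked points. By the Gauss--Bonnet formula, a disk bounded by one horizontal and one vertical segment contains a pole. So does a right-angled quadrilateral, with sides alternately horizontal and vertical, whose vertical sides have different heights.

The {\bf mirror} of a statement is obtained by replacing $f$ with $f^{-1}$, which exchanges the two foliations.

\subsection{Rails and Walls}

Let $P$ be a maximal set of fixed points of $f$ such that $f$ is isotopic to the identity relative to $P$; compare \cite{Jau}. It is finite. Let $\widetilde\Sigma$ be the universal cover of $\Sigma=S_g\setminus P$, let $G$ be the deck group, and let $F$ be the lift of $f$ that commutes with $G$. The map $F$ has no fixed point, since by the Birman exact sequence we could add its projection to $P$. From now on, poles and leaves are taken in $\widetilde\Sigma$. There are at most $n$ $G$-orbits of poles, and each pole $z$ satisfies $Fz=h_zz$ for some $h_z\in G\setminus\{1\}$.

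A {\bf rail} is an $F$-invariant lift of a horizontal prong issuing from a point of $P$. A {\bf wall} is an $F$-invariant lift of a vertical prong issuing from a point of $P$. At each point of $P$, either all the prongs lift to rails and walls or none do. In the second case we call the point {\bf rotating}. The group $G$ acts freely on rails and on walls.

\begin{lemma}\label{lem:count}
The rails form $k$ orbits under $G$, as do the walls, where $k=2g-2+|P|\geq2g-1$.
\end{lemma}

\begin{proof}
Blow up each point of $P$ to its circle of directions. The resulting map of a compact surface is homotopic to the identity, so the Nielsen class of the lift $F$ has index $\chi(\Sigma)$; see \cite{Jia}. This class consists of the prong directions at the non-rotating points. A horizontal direction has index $0$, a vertical direction has index $-1$, and there are equally many of each. Since $\chi(\Sigma)\neq0$, the set $P$ is nonempty.
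\end{proof}

\subsection{Brouwer Lines}\label{sub:brouwer}

A {\bf Brouwer line} for a homeomorphism $F$ of the plane is a properly embedded oriented line whose closed right side is mapped by $F$ into its open right side.

\begin{thm}[Le Calvez \cite{LeC}]
Let $F$ be an orientation preserving homeomorphism of the plane without fixed points. Suppose it commutes with a group $G$ of orientation preserving homeomorphisms acting freely and properly. Then there is a $G$-invariant oriented topological foliation by Brouwer lines, and every point $x$ is joined to $Fx$ by a path transverse to it.
\end{thm}

Blow up each rotating point of $P$ to a circle, attach a half-open annulus, called a {\bf cap}, and extend $f$ to the cap as a product. The universal cover of the new surface is a plane containing $\widetilde\Sigma$, on which $F$ still has no fixed point. We apply Le Calvez's theorem there and call the leaves of his foliation {\bf lines}. The caps are needed only in the appendix.

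The lines form a simply connected oriented $1$-manifold, which need not be Hausdorff. An {\bf interval} is the set of lines met by a transverse path. It is ordered in the direction of $F$, which we call {\bf downstream}, and the intersection of two intervals is an interval. Two open intervals have the same {\bf initial germ} if they share an initial subinterval, and {\bf terminal germs} are defined likewise. A line is {\bf near} a germ if it lies in a sufficiently short interval representing it. If an interval continues past a germ, the first line beyond the germ is called a {\bf limit line}. Distinct limit lines of a terminal germ have disjoint right sides.

The {\bf itinerary} $\cL_x$ of a point $x$ is the open interval of lines that have points of the orbit of $x$ on both sides. The {\bf strip} of a line $\phi$ is the open set
\[\Omega_\phi=\{x\in\widetilde\Sigma:\phi\in\cL_x\}.\]
For a rail or wall $\ell$, let $J(\ell)=\{\phi:\ell\subset\Omega_\phi\}$. The germs of $x$ and of $\ell$ are by definition those of $\cL_x$ and of $J(\ell)$. A rail and a wall {\bf cross} if they intersect and lie in a common strip. The following is proved in the appendix.

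\begin{prop}\label{prop:lines}
The following statements and their mirrors hold, where $\ell$ is any rail.
\begin{enumerate}[(a)]
\item Every nonempty strip is a plane on which $F$ is conjugate to a translation.
\item Points of one horizontal leaf have the same initial germ. The set $J(\ell)$ is a nonempty open initial subinterval of $\cL_x$ for every $x\in\ell$.
\item If distinct translates $h_i\ell$ lie in $\Omega_\phi$ and meet a fixed compact subset of it, then $h_i^{-1}\phi$ tends to the terminal germ of $\ell$.
\item There is no infinite sequence of walls $s_i$ crossing $\ell$ in which each $J(s_{i+1})$ starts strictly before $J(s_i)$.
\item Let $\xi$ be the terminal germ of $\ell$, and suppose that no wall crossing $\ell$ has terminal germ $\xi$. Then some vertical leaf, whose points have terminal germ $\xi$, meets infinitely many translates of $\ell$ by the stabilizer of $\xi$.
\end{enumerate}
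\end{prop}

The rails in a strip project to disjoint essential circles in the annulus $\Omega_\phi/F$, so they are linearly ordered.

\begin{lemma}\label{lem:between}
If two rails in a strip are joined there by a vertical segment, then a pole lies between them. Only finitely many rails lie between two given rails of a strip. The rails with a given terminal germ form either a finite set or a bi-infinite sequence. In the second case the stabilizer of the germ is infinite cyclic and acts by shifts. The mirror statements also hold.
\end{lemma}

\begin{proof}
A vertical segment crossing the region between the rails and its image under $F$ bound a quadrilateral with unequal vertical sides. This proves the first claim. Any two rails of a strip are joined by a finite chain of horizontal and vertical segments, and there are finitely many poles between them modulo $F$. This proves the second. Finally, any finitely many rails with one terminal germ lie in a common strip. The stabilizer acts on these rails freely, preserving order, with finitely many orbits.
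\end{proof}

\section{The Upper Bound}\label{sec:upper}

\begin{thm}\label{thm:upper}
If $g/n$ is sufficiently large, then $\PB_n(S_g)$ contains a pseudo-Anosov class of dilatation at most $\Lambda_{g,n}+O(1)$.
\end{thm}

All implied constants in this section are universal. We push the marked points along $n$ loops with $2g-1$ crossings in total. The loops are built by repeatedly splicing in a piece that raises the genus by two. This idea comes from Aougab--Huang \cite{AH}, and related square-tiled surfaces appear in \cite{Jef,AMN}.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
\emph{The surface.} Take unit squares, each marked with a west-to-east arrow and a south-to-north arrow through its center. For a permutation $w=(w_1,\dots,w_m)$ of $1,\dots,m$, form the {\bf piece} $w$ from $m$ squares. Glue the east side of square $i$ to the west side of square $i+1$, and the north side of square $w_i$ to the south side of square $w_{i+1}$. The four free sides are a horizontal entrance and exit and a vertical entrance and exit.

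Given pieces indexed by $j\in\mathbb Z/n$, glue the horizontal exit of piece $j$ to the vertical entrance of piece $j+1$, and the vertical exit of piece $j+1$ to the horizontal entrance of piece $j$, respecting orientations. The arrows join up into $n$ loops on a closed surface.

The vertices of this surface correspond to the closed walks along the loops, in either direction, that turn left in every square. For each heading with which a walk can enter a piece, the table lists the squares it visits and the heading with which it leaves.
\[\begin{array}{c|llll}
\text{piece}&E&N&W&S\\\hline
(1)&1;\,N&1;\,W&1;\,S&1;\,E\\
(2,1)&1;\,N&212;\,E&2;\,S&121;\,W\\
(1,3,2)&1323;\,E&1;\,W&312;\,N&2321;\,S\\
(1,5,3,2,4)&1542321;\,S&1;\,W&512435;\,E&453234;\,N\\
(1,3,2,5,4)&13234;\,N&1;\,W&52321;\,S&454312545;\,E
\end{array}\]
Each row accounts for all $4m$ corners, so no walk closes up inside a piece. In the last row, each walk meets square $1$ once, with its original heading. Replacing that square by a piece $w$ shows that appending $(m+2,m+1,m+4,m+3)$ to $w$ does not change the number of vertices.

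If every piece is $(1)$, then the headings $E$ form one closed walk and the headings $W$ form another. The headings $N$ and $S$ together form one walk if $n$ is odd and two if $n$ is even. In the even case, changing one piece to $(2,1)$ merges those two. Changing a further piece to either $(1,3,2)$ or $(1,5,3,2,4)$ then merges the three remaining walks.

Put $\kappa=(2g-1)/n$. Make the last choice so that the number of squares is $2g-1$ modulo $4$. Then append squares four at a time until piece $j$ has $k_j$ squares, where
\[D_j=\sum_{i=1}^j(k_i-\kappa)=O(1)\qquad\text{and}\qquad D_n=0.\]
The surface has $2g-1$ squares and one vertex $p$, so it has genus $g$.

\emph{The braid.} Put a marked point at each horizontal entrance. Move all the points horizontally through their pieces, and then move them all vertically through the next pieces. These two {\bf passes} define $f\in\PB_n(S_g)$.

Suppose a power of $f$ fixes an essential curve $\delta$ of the marked surface. If $\delta$ bounds a disk in $S_g$, then two of the loops have freely homotopic powers. This is impossible, since the loops are cores of distinct maximal flat cylinders. So $\delta$ is essential in $S_g$. The lifted braid then preserves both sides of each lift of $\delta$, so no lifted loop has endpoints linked with those of a lift of $\delta$. But a flat geodesic through $p$ representing $\delta$ must cross some loop transversely, because the complement of the loops is a disk. In nonpositive curvature this forces linked endpoints. Hence $f$ is pseudo-Anosov.

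\emph{The dilatation.} Let $\nu$ be large and put $\theta=2/(\nu-\nu^{-1})$. Suppose that in each piece we can label the sides of the squares by positive numbers so that:
\begin{enumerate}[(i)]
\item a square with west label $x$ and south label $y$ has east label $x+\theta y$ and north label $y+\theta x$;
\item if an exit labeled $x'$ is glued to an entrance labeled $x''$, then $x'+\theta x''\leq\nu x''$.
\end{enumerate}
We claim that $\lambda(f)\leq\nu^2$. Carry a curve along with the isotopy, which we take to fix $p$, and treat $p$ as a puncture. Call the geometric intersection number of an arc with this curve its {\bf size}. When a marked point lies on a side, it divides the side into two halves. If the side had size $B$ before the point arrived, the triangle inequality shows that the sizes of the halves differ by at most $B$. If one half has size $u$, the side therefore has size at most $2u+B$ afterwards.

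Scale the labels by a large constant. We prove the following by induction. When a point enters a square during pass $t$ through a side labeled $x$, the half ending at the southwest corner has size at most $\nu^tx$, and the side afterwards has size at most $\theta\nu^{t+1}x$. The second bound follows from the first, since $2\nu^t+\theta\nu^{t-1}=\theta\nu^{t+1}$. The other incoming side of the square, labeled $y$, has size at most $\theta\nu^ty$. So when the point leaves the square, the half adjacent to that side has size at most $\nu^t(x+\theta y)$. Inside a piece, this is the half needed for the next square. At an exit we may need the other half, which has size at most $\nu^t(x'+\theta x'')\leq\nu^{t+1}x''$. This completes the induction. Intersection numbers therefore grow at most like $\nu^t$, which proves the claim.

It remains to find labels. Choose $S_j>0$ with $\log(S_{j+1}/S_j)=-2\theta(D_j-\bar D)$, where $\bar D$ is the mean of the $D_j$. Then
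\[\frac{S_{j+1}+S_{j-1}}{2S_j}=(1+\theta)^{\kappa-k_j}\bigl(1+O(\theta^2)\bigr).\]
Label the horizontal and vertical entrances of piece $j$ by $x=S_{j+1}/(\nu-\theta)$ and $y=S_{j-1}/(\nu-\theta)$, and solve (i). For small $\theta$ the solution is positive. The initial piece, of length $m\leq5$, multiplies the sum of the two labels by $(1+\theta)^m(1+O(\theta^2))$ and leaves their difference $O(\theta x)$. Each appended transposition multiplies the sum by
\[\theta+\frac1{1-\theta}=(1+\theta)^2+O(\theta^3)\]
and the difference by $-\theta+1/(1+\theta)\in(0,1)$. Both exit labels are therefore at most
\[\frac{S_j}{\nu-\theta}\left((1+\theta)^\kappa e^{O(\theta^2+\kappa\theta^3)}+O(\theta)\right).\]
Condition (ii) asks that they be at most $S_j$. For a universal $C_1$, this holds once
\[\log\nu-\kappa\log(1+2/\nu)\geq C_1(\nu^{-2}+\kappa\nu^{-3}).\]
The left side vanishes at $\nu_0=\sqrt{\Lambda_{g,n}}$ and has derivative at least $\nu^{-1}+\kappa\nu^{-2}$. So we may take $\nu=\nu_0+C_1/\nu_0$, and then $\nu^2=\Lambda_{g,n}+O(1)$.
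\end{proof}

\section{Events and Weights}\label{sec:events}

We return to the setting of Section \ref{sec:prelim}. We will sort the rails and walls into {\bf events}, which play the role of the crossings in the heuristic. All choices from now on are made equivariantly under $G$ and $F$.

\subsection{Events}

A rail that crosses no wall is {\bf lone}. Any other rail is {\bf assigned} to the earliest initial germ of a wall crossing it, which exists by Proposition \ref{prop:lines}(d). A wall is {\bf lone} if it crosses no rail assigned to its own initial germ.

\begin{lemma}\label{lem:lone}
Let $\xi$ be the terminal germ of a lone rail. The rails with terminal germ $\xi$ are all lone and form a bi-infinite sequence. Any two are joined by a vertical segment whose points have terminal germ $\xi$. They can be numbered $(\ell_i)_{i\in\mathbb Z}$ so that, for each compact set lying in all strips near $\xi$, the indices of the rails meeting it are bounded above. The mirror statement holds for lone walls.
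\end{lemma}

\begin{proof}
Proposition \ref{prop:lines}(e) applies to a lone rail $\ell$. Its mirror applies to a lone wall, because a crossing rail with the same initial germ would be assigned to that germ. With Lemma \ref{lem:between}, this gives the sequence and, after translating, the segments.

A wall crossing some $\ell_i$ lies in the strips near $\xi$. It would lie between two translates of $\ell$ and so cut across a vertical segment, which is impossible. In the same way, no rail is assigned to the initial germ of a lone wall.

Choose a generator $h$ of the stabilizer of $\xi$ such that $h\phi\geq\phi$ for lines $\phi$ arbitrarily near $\xi$, and number the rails so that $h$ increases the index. By Proposition \ref{prop:lines}(b), any $\ell_i$ meeting $\Omega_\phi$ lies in it. The last claim now follows from Proposition \ref{prop:lines}(c).
\end{proof}

We call these sequences {\bf lone rail events} and {\bf lone wall events}.

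\begin{lemma}\label{lem:ordinary}
The remaining rails and walls can be partitioned into finite sets, called {\bf ordinary events}, with the following properties. Each event $E$ contains rails and walls, and each of its rails crosses each of its walls. It is placed on a line $\phi_E$ whose strip contains it, and the events on any one line are totally ordered. A wall in $\Omega_{\phi_E}$ that crosses a rail of $E$ belongs to $E$ or to a later ordinary event.
\end{lemma}

\begin{proof}
Consider the rails assigned to a germ $\xi$ and the walls with initial germ $\xi$. By Lemma \ref{lem:lone}, if there are any such rails then each of these prongs crosses another.

Suppose there are finitely many. Choose a wall that crosses an inclusion-minimal set $N$ of these rails. The first event consists of $N$ and all the walls that cross exactly $N$. After removing it, each remaining prong still crosses a remaining one, and we repeat.

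Suppose there are infinitely many. Choose a generator $h$ of the stabilizer with $h\phi\geq\phi$ for lines $\phi$ arbitrarily near $\xi$, and number the walls so that $h$ increases the index. By the mirror of Proposition \ref{prop:lines}(c), the walls crossing a given rail have a least index, which we call the level of the rail. The level of a wall is the largest level of a rail that it crosses. Each level is finite, and each of its prongs crosses another of the same level. Apply the finite procedure to the levels in increasing order, periodically.

In the finite case, place all these events on one line $\phi$ near $\xi$. In the infinite case, place one period of them on a line $\phi$ near $\xi$ with $h\phi\geq\phi$, and their translates on the lines $h^j\phi$. By Proposition \ref{prop:lines}(d), we can take $\phi$ so near $\xi$ that every wall in $\Omega_\phi$ crossing one of the finitely many rails in question has initial germ $\xi$.

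Events from different germs may be placed on the same line. We order them by the intervals leading from their germs to that line: the longer first if these are nested, and the left one first if they branch.
\end{proof}

Let $a$ and $b$ denote the numbers of rails and walls in an event, modulo its stabilizer. Summing over $G$-orbits of events gives
\begin{equation}\label{eq:sum}\sum a=\sum b=k.\end{equation}

\subsection{Weights}

A {\bf moment} $\tau$ is a line $\phi$ together with an initial segment of the events placed on it. A wall in $\Omega_\phi$ is {\bf active} at $\tau$ if it is lone or if its event has already occurred. A path is {\bf allowed} at $\tau$ if it lies in $\Omega_\phi$ and avoids the active walls. The {\bf weight} of $x\in\Omega_\phi$ is
\[m_\tau(x)=\lim_{j\to\infty}\ \inf\{\text{heights of allowed paths from $x$ to }F^j\phi\}\in[0,\infty].\]
Let $d_\tau(x,x')$ be the smaller of $m_\tau(x)+m_\tau(x')$ and the infimum of the heights of allowed paths from $x$ to $x'$.

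Consider a path from $x\in\Omega_\phi$ that is allowed at a later moment of the itinerary of $x$. It avoids the walls active at $\tau$, since each of these is contained in the later strip or disjoint from it. It can leave $\Omega_\phi$ only by crossing $F^j\phi$ for all large $j$, which takes height at least $m_\tau(x)$. It follows that $m_\tau$ and $d_\tau$ are nondecreasing in $\tau$. Also, for a pole $z$,
\begin{equation}\label{eq:period}m_\tau(Fz)=m_\tau(z)/\lambda\qquad\text{and}\qquad m_{h_z\tau}(z)=\lambda\,m_\tau(z).\end{equation}
So the weight of a pole is always zero, always infinite, or always in $(0,\infty)$.

We write $m^-$ and $d^-$ for the values just before an event, and $m^+$ for the weight just after it. For a lone rail event, ``after'' means the first moment on a limit line of its germ. ``Before'' means a moment near the germ, and $m^-$ is the limit of the weights there. For a lone wall event the roles are reversed. Planar arguments about a lone event take place in a strip near its germ that contains the compact sets involved. By Lemma \ref{lem:ordinary} and the definition of a lone rail, the rails of an event are allowed paths before it. Hence $m^-=0$ on them.

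A pole is {\bf trapped} by a lone rail event if its terminal germ is the germ of the event, so that it reaches no limit line. It is trapped by a lone wall event if its initial germ is the germ of the event. We put $m^-=0$ for trapped poles.

An {\bf escape path} is a path allowed after the event that ends on $F^j\phi$. Statements about escape paths are meant for all large $j$, and bounds on their heights hold up to an error that tends to zero. The {\bf trail} of a pole $y$ with $m^-(y)>0$ is the longest initial part of its horizontal prong that is allowed before the event. If it stops on a wall, we continue it upstream along that wall, where no escape path can meet it. The weight $m^-$ equals $m^-(y)$ on the horizontal part. Thus a trail stays to the left of some $F^i\phi$, and no tail of it lies in a compact part of the strip. For a pole trapped by a lone rail event, the vertical prong serves as its escape path. For a pole trapped by a lone wall event, the horizontal prong serves as its trail.

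\section{An Explicit Lower Bound}\label{sec:explicit}

We now show that every rail and every wall forces some escape paths to meet some trails.

\subsection{Frames}

A {\bf frame} consists of {\bf dividers} and {\bf channels}, as follows. For an ordinary event, work in the part of its strip between the nearest previously active walls, if there are any.
\begin{itemize}
\item In the {\bf rail frame} of an ordinary event, the dividers are its rails and the channels are the regions complementary to its walls.
\item In the {\bf wall frame} of an ordinary event, the dividers are its walls and the channels are the two sides of one chosen rail $\ell^*$ of the event.
\item A lone event has one frame, a rail frame or a wall frame. The dividers are its prongs and the channels are the strips of the limit lines of its germ.
\end{itemize}
In every case the complement of the channels is a union of leaves transverse to the dividers. Each divider meets the channels in bounded {\bf arcs}, and each arc separates its channel. By the {\bf end} of a channel we mean its downstream end in a rail frame and its upstream end in a wall frame.

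A {\bf block} is the region between two dividers or on one side of a divider. A {\bf cell} is a block between consecutive dividers. A {\bf room} of a block is a component of its intersection with a channel. At most one boundary arc of a room separates it from the end of its channel. This arc is its {\bf exit}, and every bounded room has one. For a trapped pole, the room is the initial segment in the block of the prong specified above, and the exit is the endpoint of that segment. A pole in a block {\bf faces} the divider that contains the exit of its room.

A block between two dividers is crossed by a leaf segment outside the channels. So its rooms are bounded, and it contains a pole by Lemma \ref{lem:between}. No such pole $z$ is trapped, since $h_z$ would then stabilize the germ and fix a cell.

\begin{lemma}\label{lem:uturn}
Suppose a path in a room joins two different arcs of one divider. Then it encloses a pole that faces this divider, with exit between the two arcs.
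\end{lemma}

\begin{proof}
The path and the divider enclose a disk whose boundary contains an endpoint of one of the arcs. The transverse leaf entering the disk there avoids the channels, so it cannot meet the path. It cannot stay in the disk either. Thus it ends at a pole, which is trapped, or it returns to the divider and cuts off a smaller disk. That disk contains a pole.
\end{proof}

We call a disk cut off from a divider by a leaf outside the channels a {\bf pocket}. In a frame we consider only poles that are trapped, lie in a cell, or lie in a pocket.

\begin{lemma}\label{lem:step}
Let $K$ and $K'$ be blocks on opposite sides of a divider $\ell$, each containing a pole that faces $\ell$. For a lone event, assume that one of them lies between two dividers. Then there are poles $z_1,\dots,z_{2r}$ facing $\ell$, in distinct $F$-orbits and alternately in $K$ and $K'$, and an integer $p\leq r$, with the following property. Put $z_{2r+1}=F^pz_1$. Every escape path starting in the room of $z_i$ meets every trail passing through the room of $z_{i+1}$.

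In a rail frame, they meet in the room just beyond the exit of $z_i$. In a wall frame, they meet in the room just beyond the exit of $z_{i+1}$.
\end{lemma}

\begin{proof}
Consider a rail frame, and fix a reference pole facing $\ell$ in each block. Let $z\in K$ face $\ell$, with exit $e$. Let $Y$ be the room of $K'$ beyond $e$; for a trapped pole this is the next segment of its prong. An escape path from the room of $z$ passes through $e$, and then through the exit $e'$ of $Y$ if there is one. If it leaves $Y$ by any other arc, it can return only by that arc. We replace such excursions by segments of dividers, which no trail meets. This gives a path $\gamma$ in the closure of $Y$, starting on $e$ and ending on $e'$ or far downstream.

Let $w$ be the first $F$-translate of the reference pole of $K'$ whose exit is downstream of $e$. We choose a successor $z'$ of $z$ in one of two ways.

Suppose $e'$ lies on $\ell$ and is no further downstream than the exit of $w$. Let $z'$ be the pole given by Lemma \ref{lem:uturn}; if $z$ is trapped, $Y$ itself cuts off a pocket and we take a pole in it. A trail through the room of $z'$ must leave the disk enclosed by $\gamma$ and $\ell$, so it meets $\gamma$.

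Otherwise let $z'=w$, whose room is different from $Y$. If $\gamma$ returns to $\ell$, it encloses this room and we conclude as before. If $\gamma$ ends on the other divider of $K'$, extend it downstream along that divider. Now $\gamma$, $\ell$ and $F^j\phi$ enclose a compact region adjacent to the exit of $w$. Start at this exit, pass through the room of $w$ to the given trail, and follow the trail. We must leave the compact region, and for large $j$ we can do so only where the trail meets the original path $\gamma$.

Define successors on $K'$ in the same way, equivariantly under $F$, and iterate from the reference pole $w_0\in K$. By induction, the exit reached after $2N$ moves is no further downstream than that of $F^Nw_0$. At least one of the blocks has finitely many poles facing $\ell$ modulo $F$, so the sequence is eventually periodic modulo $F$. A minimal period has some length $2r$ and shifts by some $F^p$, with $p\leq r$.

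For a wall frame, exchange trails with escape paths and upstream with downstream, and number the cycle in reverse. A trail does pass through every exit that separates it from the upstream end. Indeed, the region cut off by an exit has only a compact part to the left of any $F^i\phi$. For the same reason, after its excursions are removed a trail that reaches no further exit still leaves every compact set.
\end{proof}

We call such a cycle a {\bf step}, and we call its poles and their $F$-translates {\bf participants}. After a step we {\bf merge} $K$ and $K'$ into one block.

\begin{lemma}\label{lem:schedule}
The blocks of any frame can be merged so that Lemma \ref{lem:step} applies once at each divider. For a lone event, the sequence of steps is bi-infinite and periodic.
\end{lemma}

\begin{proof}
Take a finite row of blocks in which the first has a pole facing the second and the last has a pole facing the one before it. Every intermediate block has a pole facing one way or the other, so some adjacent pair face each other. For an ordinary event, the two outer blocks always contain pockets. We may therefore start from the cells and the outer blocks and merge until one block remains.

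For a lone event, number the dividers as in Lemma \ref{lem:lone}, and let $K_i$ be the side of $\ell_i$ that contains the lower dividers. Take a pole $z$ in a cell and a path $\delta$ from $z$ to $Fz$ in its channel. The indices of the dividers met by $\delta$ are bounded above. No such path stays between two dividers, because of the segments in Lemma \ref{lem:lone}. So if $\ell_i$ is below $z$, we cannot push $\delta$ out of $K_i$, and some part of $\delta$ in $K_i$ joins two different arcs. By Lemma \ref{lem:uturn}, every $K_i$ has a pole facing $\ell_i$.

Every arc separating $z$ from the end of its channel meets an $F$-translate of $\delta$. So there is a lowest divider $\ell_i$ above $z$ that carries no such arc. We claim that for $i'<i$, the block between $\ell_{i'}$ and $\ell_i$ has a pole facing $\ell_{i'}$. If $z$ lies in this block, take $z$. Otherwise the first separating arc on $\ell_{i'}$ leads into a room whose exit is also on $\ell_{i'}$, and Lemma \ref{lem:uturn} applies.

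Let $q$ be the period of the sequence of dividers. By the first paragraph, we can merge $K_{i-q}$ and the next $q$ cells into $K_i$. Repeat this periodically.
\end{proof}

\subsection{The Cost of a Step}

\begin{lemma}\label{lem:positive}
A participant that is not trapped has positive finite weight. A trapped participant takes part in no other event.
\end{lemma}

\begin{proof}
Let $z$ be an untrapped pole in a cell or pocket. Its vertical prong reaches a rail of the event or, for a lone wall event, leaves its channel. Hence $m^-(z)<\infty$. Its horizontal prong meets a vertical leaf that escape paths must avoid. A band of nearby horizontal leaves then cuts $z$ off, so $m^+(z)>0$. Now use \eqref{eq:period}.

If $z$ is a trapped participant, then $h_z$ stabilizes the event, and a prong of $z$ meets a divider. Applying powers of $h_z^{-1}F$, we see that for every $\phi\in\cL_z$ there are dividers lying in $\Omega_\phi$ that accumulate at $z$. If they are lone rails, then the weight of $z$ is zero, so $z$ is never an untrapped participant.

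If they are lone walls, then they follow the vertical prong of $z$ arbitrarily far. Suppose $z$ took part in another event. Then these walls would cross one of its rails or, for a lone wall event, leave the channel of $z$. The first contradicts Lemma \ref{lem:ordinary} or the definition of a lone rail. The second is impossible because that channel is one of the strips $\Omega_\phi$. Since $z$ has only one terminal germ, this covers all cases.
\end{proof}

We will give each participant a {\bf running weight} $\omega$, with $\omega(Fz)=\omega(z)/\lambda$, which is nondecreasing as the steps are carried out. For an untrapped pole it will stay in $[m^-,m^+]$. If the running weights in a step are positive and finite, its {\bf cost} is
\[\sum_{i=1}^{2r}\log\frac{\omega_{\rm new}(z_i)}{\omega_{\rm old}(z_i)}.\]
For a fixed pole, the intervals $[\omega_{\rm old},\omega_{\rm new}]$ coming from all steps have disjoint interiors, by monotonicity and Lemma \ref{lem:positive}. Translation by $h_z$ multiplies them by $\lambda$. Summing over $G$-orbits of steps, we get
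\begin{equation}\label{eq:budget}\text{total cost}\leq n\log\lambda.\end{equation}

Suppose a step increases each $\omega(z_i)$ by at least $\alpha_i\,\omega_{\rm old}(z_{i+1})$, and let $\alpha$ be the geometric mean of the $\alpha_i$. The ratios $\omega_{\rm old}(z_{i+1})/\omega_{\rm old}(z_i)$ have product $\lambda^{-p}\geq\lambda^{-r}$. Since $t\mapsto\log(1+e^t)$ is convex,
\begin{equation}\label{eq:cost}\text{cost of the step}\geq2\log\bigl(1+\alpha/\sqrt\lambda\bigr).\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
Carry out the steps of each rail frame. Give every pole a list $\cP(z)$, initially empty. At a step, simultaneously add $z_{i+1}$ and the old list $\cP(z_{i+1})$ to $\cP(z_i)$, omitting trapped poles. For a lone event, begin at an arbitrarily early step and take the increasing union of the resulting lists. Put
\[\omega(z)=m^-(z)+2\sum_{y\in\cP(z)}m^-(y).\]

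By induction, $\cP(z)$ lies in the current block of $z$, and any two members of $\cP(z)\cup\{z\}$ are separated by a rail. By Lemma \ref{lem:step} and induction, every escape path from $z$ meets the trail of each $y\in\cP(z)$ inside the current room of $z$. Since $m^-$ vanishes on the rails, the path has height at least $\omega(z)$. Thus $\omega(z)\leq m^+(z)$ when $z$ is not trapped.

A trapped participant receives a positive amount from an untrapped pole, and it passes its whole list to an untrapped pole. By periodicity, its running weight is always positive and finite.

A step increases $\omega(z_i)$ by
\begin{equation}\label{eq:gift}\omega_{\rm old}(z_{i+1})+m^-(z_{i+1}).\end{equation}
So \eqref{eq:cost} holds with $\alpha=1$. There is one step for each rail, and the theorem follows from \eqref{eq:budget} and Lemma \ref{lem:count}.
\end{proof}

\section{The Sharp Lower Bound}\label{sec:sharp}

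\begin{thm}\label{thm:sharp}
If $\lambda\geq10^{12}$, then $\lambda\geq\Lambda_{g,n}$.
\end{thm}

Assume $\lambda\geq10^{12}$, and put
\[c=2\log\bigl(1+2/\sqrt\lambda\bigr)\leq4\cdot10^{-6},\qquad\eta=10^{-3}.\]
It suffices to show that $n\log\lambda\geq kc$. By concavity, the right side of \eqref{eq:cost} is at least $\alpha c/2$ when $\alpha\leq2$.

The increase \eqref{eq:gift} is nearly $2\omega_{\rm old}(z_{i+1})$ unless $z_{i+1}$ has already gained a lot during the event. In large events this can happen, and we recover the loss from the wall frame. We call an ordinary event with $a=b=1$ {\bf simple}. Simple events give exactly the required cost, and the others will give it with room to spare.

A {\bf face} of an ordinary event is a bounded region complementary to its rails and walls. A face of a lone event is a room of a cell. Poles in one face share all their rooms. So in Lemma \ref{lem:step} we may require every participant lying in a face to be a prescribed {\bf representative} of that face.

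\subsection{Simple Events}

In a simple event, choose representatives arbitrarily and carry out the one step of the wall frame. Let $z$ be any pole in the face of $z_i$. An escape path from $z$ leaves that face through the rail and afterwards meets the trail of $z_{i+1}$. Hence
\begin{equation}\label{eq:simple}m^+(z)\geq m^-(z)+2m^-(z_{i+1}).\end{equation}
We say that $z_i$ {\bf spends} the interval of weights that starts at $m^-(z_i)$ and has length
\[\min\{2m^-(z_{i+1}),\ \eta\,m^-(z_i)\}.\]
The intervals spent in one simple event have total logarithmic length at least $c$. This follows from \eqref{eq:cost} if the first term is always the minimum, and from $\log(1+\eta)\geq c$ otherwise.

Let $k_0$ be the number of $G$-orbits of simple events, and let $W$ be $n\log\lambda$ minus the total logarithmic length spent in them. We must show that
\begin{equation}\label{eq:goal}W\geq(k-k_0)c.\end{equation}

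\subsection{Choosing Representatives}

In a wall frame, the trails met by an escape path need not be separated by rails, so their weights need not add. We choose representatives so that they almost always nearly do.

Let $z$ be a pole of positive finite weight. Its unspent weights form a subset of $(0,\infty)$ invariant under multiplication by $\lambda$. Let $W_z$ be the logarithmic measure of this set per period, so that $\sum W_z\leq W$ over $G$-orbits of such poles. If $W_z\leq\eta$, we call all of $(0,\infty)$ one {\bf epoch} of $z$. Otherwise we divide $(0,\infty)$ periodically into intervals, again called epochs, each with unspent logarithmic measure at most $\eta$. We need at most $2W_z/\eta$ of them per period. In both cases,
\begin{equation}\label{eq:unspent}\text{the unspent weights below $m$ in any one epoch have length at most }2\eta m.\end{equation}
The group $G\times\langle F\rangle$ is left-orderable and acts freely on pairs consisting of a pole and a bounded epoch. Fix an invariant total order on these pairs.

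Consider the wall frame of an event that is not simple. The {\bf past} of a pole $z$ is the set of moments of its itinerary, up to the event, at which its weight lies in the same epoch as $m^-(z)$. In each face, choose a representative whose past is maximal under inclusion. Among poles with the same past and bounded epochs, take the first in the fixed order.

A representative that takes part in such a frame is {\bf new} if this is the first time it does so during its epoch. This happens at most once in a bounded epoch, and never in an unbounded one. So there are at most $2W/\eta$ new participants, modulo $G$ and $F$.

\begin{lemma}\label{lem:apart}
Let $y$ and $y'$ be distinct representatives taking part in the wall frame of an event that is not simple. If neither is new, then an escape path needs height at least $(1-5\eta)(m^-(y)+m^-(y'))$ to pass from the trail of one to the trail of the other.
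\end{lemma}

\begin{proof}
If the poles come from different limit lines, the path must leave both channels, and the claim is clear. Otherwise it suffices to bound $d^-(y,y')$.

A {\bf separation} is either the germ at which the two itineraries come together, or an earlier event in whose wall frame one pole takes part as a representative while the other is not in its face. After a separation, $d_\tau(y,y')$ is at least the sum of the two weights just before it. Indeed, a path between the poles must leave their former strips or pass through a rail of that event.

Suppose the epochs are not both unbounded. We claim that a separation occurs within both pasts. If neither past contains the other, then both extend to before the itineraries come together. Otherwise, suppose that the past of $y$ lies in that of $y'$, and that $y'$ comes first if they are equal. Since $y$ is not new, it was a participating representative at an earlier event in its past. The same comparison of pasts held then, so $y'$ was not in its face. This proves the claim.

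Measure the growth of the two weights from just before the last separation. If there is none, both epochs are unbounded and we measure from weight zero. Put $M=m^-(y)+m^-(y')$. By \eqref{eq:unspent}, the unspent growth is at most $2\eta M$. At most $\eta M$ is spent at the last separation itself. Whenever one pole spends after that, the other is in its face and has at least as much unspent growth, by \eqref{eq:simple}. The total growth is therefore at most $5\eta M$, and $d^-(y,y')\geq(1-5\eta)M$.
\end{proof}

\subsection{The Remaining Events}

Fix an event that is not simple. If it is ordinary, use the first $a-1$ steps of its rail frame, let $\ell^*$ be the rail that remains, and then use all $b$ steps of the wall frame. If it is lone, use all the steps of its frame.

Call a participant {\bf bad} if it is new, if $m^+>(1+\eta)m^-$, or if it lies in no face. Call it {\bf good} otherwise. Participants with no face occur only in the blocks $K_i$ of a lone event. Let $B$ be the number of bad participants that lie in faces, modulo $F$ and the stabilizer of the event.

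\begin{prop}\label{prop:event}
There are running weights for which these steps have total cost at least
\[1.05\,c\left(\frac{2a+b}3-B\right).\]
\end{prop}

\begin{proof}
Carry out the rail steps as in the proof of Theorem \ref{thm:explicit}, and let $\omega_1$ be the resulting running weight. If there are no rail steps, then $\omega_1=m^-$.

Next carry out the wall steps in \emph{reverse} order, so that each one splits a block in two. Give every pole a second list $\cQ(z)$, initially empty. At a step, add the old list $\cQ(z_{i+1})$ to $\cQ(z_i)$, and also add $z_{i+1}$ if it is good. For a lone event, take increasing unions as before. By induction, the lists of the poles in a block consist of poles outside that block, and modulo $F$ no entry is repeated among them.

We claim that every escape path starting in the current room of $z$ meets the trail of each $y\in\cQ(z)$. Rooms only shrink, so old entries keep this property. By Lemma \ref{lem:step}, an escape path from the new room of $z_i$ meets the trail of $z_{i+1}$ at a point of the old room of $z_{i+1}$. From there it goes on to meet the trails listed in $\cQ(z_{i+1})$. This proves the claim.

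Let $z$ be an untrapped participant in the wall frame. Cut an escape path from $z$ at the last time it leaves the room that $z$ has after its last step. In an ordinary event we use instead the final room of $z$, which is also its room at the end of the rail steps. The cut point lies on $\ell^*$, or outside the channels of a lone event, so the first part of the path has height at least $\omega_1(z)$. Put $\beta=1-5\eta$. Applying the claim and Lemma \ref{lem:apart} to the second part gives
\begin{equation}\label{eq:A}m^+(z)\geq\omega_1(z)+2\beta\sum_{y\in\cQ(z)}m^-(y).\end{equation}
Now suppose $z=z_i$ in some wall step. The trails listed in $\cP(z_{i+1})$ pass through the room of $z_{i+1}$. By Lemma \ref{lem:step}, the second part of the path meets them all, as well as the trail of $z_{i+1}$. They are separated by rails, so
\begin{equation}\label{eq:B}m^+(z_i)\geq\omega_1(z_i)+\omega_1(z_{i+1}).\end{equation}

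\emph{Case 1: the event is ordinary and $B=0$.} During the wall steps, use the right side of \eqref{eq:A} as the running weight. A good pole always has $\omega\leq(1+\eta)m^-$. So every step, in either frame, satisfies \eqref{eq:cost} with $\alpha=1.98$. The total cost is at least $0.99\,c\,(a+b-1)$. This suffices, because $a+b-1\geq1.2\,(2a+b)/3$ when $(a,b)\neq(1,1)$.

\emph{Case 2: the event is lone or $B\geq1$.} Call a block bad if it contains a bad participant, and always regard the blocks $K_i$ of a lone event as bad. We count only the steps in which at least one of the two blocks is not bad. Merging two bad blocks lowers the number of bad blocks. So we omit at most $B-1$ steps from each frame of an ordinary event, and at most $B$ steps per period from a lone event. Thus we count at least $a-B$ rail steps and at least $b-B$ wall steps.

In a counted rail step, every second pole is good. By \eqref{eq:gift}, we can take $\alpha=\sqrt{1.99}>1.4$. The step costs at least $0.7c$.

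During the wall steps, use the running weight
\[\omega(z)=\omega_1(z)+\beta\sum_{y\in\cQ(z)}m^-(y),\]
with one addition: in a counted step in which $z_{i+1}$ is bad, add $\omega_1(z_{i+1})/2$ to the running weight of $z_i$. Only good poles receive this extra term. Each receives it at most once, since its block is not bad afterwards. Averaging \eqref{eq:A} and \eqref{eq:B} shows that $\omega\leq m^+$ for untrapped poles. As before, a trapped pole in a counted step has positive finite running weight.

A counted wall step increases $\omega(z_i)$ by at least $0.99\,\omega_{\rm old}(z_{i+1})$ if $z_{i+1}$ is good, and by at least $\omega_{\rm old}(z_{i+1})/2$ if it is bad. So we can take $\alpha=\sqrt{0.495}>0.7$, and the step costs at least $0.35c$. The total cost is at least $0.7c(a-B)+0.35c(b-B)$, which is the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
No weight is spent in an event that is not simple. So the argument for \eqref{eq:budget} shows that these events have total cost at most $W$. It also shows that at most $W/\log(1+\eta)$ of their untrapped participants have $m^+>(1+\eta)m^-$. Adding the new participants gives $\sum B\leq3001\,W$. By Proposition \ref{prop:event} and \eqref{eq:sum},
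\[W\geq1.05\,c\,(k-k_0-3001\,W).\]
Since $1.05\cdot3001\,c<0.05$, this implies \eqref{eq:goal}. Hence $n\log\lambda\geq kc\geq(2g-1)c$, which is equivalent to $\lambda\geq\Lambda_{g,n}$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Every pseudo-Anosov $f\in\PB_n(S_g)$ has a power whose dilatation lies between $10^{12}$ and $\max\{\lambda(f),10^{24}\}$. By Theorem \ref{thm:sharp}, $\max\{\lambda(f),10^{24}\}\geq\Lambda_{g,n}$. This gives both lower bounds, since $\Lambda_{g,n}\to\infty$ as $g/n\to\infty$. The upper bound follows from Theorem \ref{thm:upper} when $g/n$ is large, and from Theorem \ref{thm:loving} when $g/n$ is bounded.
\end{proof}

\appendix

\section{Itineraries of Prongs}

Here we prove Proposition \ref{prop:lines}. We work in the plane of Section \ref{sub:brouwer}, which includes the caps. Let $\widehat\Omega_\phi$ be the set of all its points whose itinerary contains $\phi$. This is the union of the bands between the lines $F^j\phi$ and $F^{j+1}\phi$, so it is a plane on which $F$ acts as a translation.

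\begin{proof}[Proof of (b)]
We prove the mirror statement. Let $R_\phi$ be the open set of points whose orbits eventually lie to the right of $\phi$. It is an increasing union of half-planes.

Every point has a neighborhood $U$ such that $FU$ lies to the right of every line meeting $U$. Let $I$ be a compact arc such that a subsequence of its forward iterates shrinks to a point modulo $G$. If $I$ met both $R_\phi$ and its complement, then $F^jI$ would meet $\phi$ for all large $j$. This is impossible once $F^jI$ lies in a translate of such a $U$. So $I$ lies in $R_\phi$ or misses it.

This applies to every vertical segment that is not on a wall. If a point $x$ of a wall lies in $R_\phi$, then the segment from $x$ to $Fx$ lies in a thin rectangle whose boundary is in $R_\phi$. So the whole wall lies in $R_\phi$. Thus $R_\phi\cap\widetilde\Sigma$ is a union of vertical leaves.

Nearby points of a vertical leaf have a line in common in their itineraries, and therefore have all later lines in common. So the terminal germ is constant on the leaf. The statement about walls follows because a wall is compact modulo $F$.
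\end{proof}

\begin{proof}[Proof of (a)]
It suffices to show that the itinerary is constant along the boundary of a lifted cap. Then $\Omega_\phi$ is a part of $\widehat\Omega_\phi$ cut off by invariant proper lines.

Let $u$ and $v$ be consecutive prong directions on this boundary. One is attracting and the other repelling, and $F^qu=hu$ and $F^qv=hv$ for some $q\geq1$ and some peripheral $h\in G$. By the argument for (b) and its mirror, all points $x$ between $u$ and $v$ have the same two germs, and hence the same itinerary. This interval is $h$-invariant and contains $\cL_u$ and $\cL_v$.

If either inclusion were proper, then $\cL_x$ would contain an $h$-invariant line. That line would project to a curve bounding an attracting or repelling neighborhood of the puncture. Points of $\Sigma$ near the projection of $x$ would then be wandering, although $f$ preserves a finite area.
\end{proof}

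\begin{proof}[Proof of (c)]
We allow the compact set to lie in $\widehat\Omega_\phi$. Let $x_i\in h_i\ell$ be points of it. The points $h_i^{-1}x_i$ of $\ell$ leave every compact set, and they do not approach the puncture from which $\ell$ issues. So $h_i^{-1}x_i=F^{j_i}y_i$, where $y_i$ lies in a fixed fundamental segment of $\ell$ and $j_i\to+\infty$. The orbit of $y_i$ crosses $h_i^{-1}\phi$ at time $j_i+O(1)$. On the other hand, it crosses any given line of $J(\ell)$ in bounded time.
\end{proof}

The last two parts use the following lemma.

\begin{lemma}\label{lem:nest}
In the situation of (c), no $G$-translate of a limit line of the terminal germ of $\ell$ lies after $\phi$ in every $J(h_i\ell)$.
\end{lemma}

\begin{proof}
Suppose $\psi$ is such a line, and is a limit line for $h\ell$. By (c), for large $i$ the element $hh_i^{-1}$ maps $[\phi,\psi]$ into an arbitrarily short interval just before $\psi$. The iterates of $\psi$ under this element decrease to a line $\chi_i<\psi$ that it preserves, and $\chi_i\to\psi$. Each $\chi_i$ projects to a closed leaf onto which the projection of $\psi$ spirals. There are at most two such closed leaves, and their lifts are locally finite. This is a contradiction.
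\end{proof}

\begin{proof}[Proof of (d)]
We may assume that the $s_i$ are translates of one wall. Each $J(s_i)\cap J(\ell)$ is a terminal subinterval of $J(\ell)$. So all the $s_i$ lie in the strip of any line of $J(s_1)\cap J(\ell)$, and they all meet a fundamental segment of $\ell$. The line of $J(\ell)$ at which $J(s_1)$ starts lies in $J(s_i)$ for all $i\geq2$. This contradicts the mirror of Lemma \ref{lem:nest}.
\end{proof}

\begin{proof}[Proof of (e)]
By density, some wall meets $\ell$. Its terminal germ is not $\xi$, so the itinerary of the common point contains a limit line $\psi$ of $\xi$. The set $\ell\cap\Omega_\psi$ is open, invariant, nonempty and not all of $\ell$. Let $I$ be one of its components and $x$ an endpoint of $I$. The strips of the limit lines are open and disjoint, so $x$ lies in none of them. Thus $\cL_x=J(\ell)$, and $x$ is not on a wall.

It follows that the forward orbit of $x$ visits infinitely often the complement of small neighborhoods of the non-rotating points. Modulo $G$, these visits lie in a compact subset of the capped surface. Between consecutive visits the orbit stays in one quadrant at a non-rotating point, so consecutive visits are a bounded distance apart.

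We first show that no translate of $\psi$ lies near $\xi$. Otherwise, take the visits just before and just after the orbit crosses such translates. After translating by elements $h_i$ and passing to a subsequence, both sequences of visits converge. We obtain lines $\phi<\phi'$ that lie in every $J(h_i\ell)$ and have a translate of $\psi$ between them. This contradicts Lemma \ref{lem:nest}.

Now choose $j_i\to\infty$ and distinct $h_i\in G$ such that $x_i=h_iF^{j_i}x$ converges, and a line $\phi$ in the itinerary of the limit. For large $i$ we have $\phi\in\cL_{x_i}=J(h_i\ell)$. The horizontal segments $h_iF^{j_i}I$ start at $x_i$ and have lengths tending to infinity. After passing to a subsequence, they all meet one vertical segment. The itineraries of the intersection points contain $\phi$ and have the same terminal germ. So the lines $h_i\psi$ all lie in one interval after $\phi$.

If $h_{i'}\psi<h_i\psi$, then $h_i^{-1}h_{i'}\psi$ lies in $J(\ell)$ after $h_i^{-1}\phi$. For large $i$ this is impossible, by (c) and the third paragraph of this proof. Hence $h_i\psi$ is eventually constant, and the elements $h_i^{-1}h_{i'}$ stabilize $\xi$ for large $i$ and $i'$.

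Finally, we may assume that the $x_i$ lie in one small flat rectangle. The vertical leaf through $x_i$ then meets all the rails $h_{i'}\ell$. Translating by $h_i^{-1}$, we see that the vertical leaf through $F^{j_i}x$ has the required properties.
\end{proof}

\end{document}
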